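\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcB}{\mathcal B}
\newcommand{\bbA}{\mathbb A}
\newcommand{\pl}{\Sigma^{\mathrm{pl}}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The Singular Set in the Kolmogorov Obstacle Problem]{Rectifiability and Generic Regularity in the Obstacle Problem for the Kolmogorov Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

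\begin{abstract}
We describe the singular set of the free boundary in the obstacle problem for $\mcL=\Delta_v-\partial_t-v\cdot\nabla_x$ on $\R^{1+2n}$. Earlier results on this free boundary concern its regular points.

We first show, with no thickness or monotonicity assumption, that the whole free boundary is rectifiable and has locally finite $\mcH^{2n}$ measure for the Euclidean distance. The singular set splits into Lipschitz strata of optimal dimensions, and it can be as large as the regular set.

We then prove that this does not happen generically. For almost every smooth perturbation of the obstacle, the singular set has locally finite $\mcH^{2n-1}$ measure. Away from points whose blow-up is a multiple of $(v\cdot e)^2$, it has locally finite $\mcH^n$ measure, and the exponent $n$ cannot be lowered. For $n=1$, the case of an Asian option on one asset, this gives the optimal result: a generic free boundary is regular outside a closed set of locally finite length.
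\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Write $z=(t,x,v)\in\R\times\R^n\times\R^n$ and $\mcL=\Delta_v-\partial_t-v\cdot\nabla_x$. The value $F$ of an American option whose payoff $\psi$ depends on a diffusing state and on its time integral solves $\min\{-\mcL F,F-\psi\}=0$. Put $u=F-\psi$ and $f=-\mcL\psi$. In an open set $D$ where $f$ is smooth and positive, we obtain
\begin{equation}\label{eq:main}
\mcL u=f\chi_{\{u>0\}},\qquad u\ge0\qquad\text{in }D.
\end{equation}
A \emph{solution} is a continuous function satisfying \eqref{eq:main} in distributions. Its free boundary is $\Gamma(u)=\partial\{u>0\}\cap D$.

Bowman \cite{Bow} proved that solutions are Lipschitz in $x$. For $f\equiv1$ he deduced that the free boundary divides into regular and singular points, as in the parabolic problem \cite{CPS}. At a \emph{regular} point $z$ the blow-ups are half-space solutions $\frac12f(z)(v\cdot e)_+^2$. At a \emph{singular} point the blow-up is a polynomial
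\begin{equation}\label{eq:poly}
p_z=-mt+\tfrac12Av\cdot v,\qquad m\ge0,\quad A\ge0,\quad m+\operatorname{tr}A=f(z).
\end{equation}
Section \ref{sec:blow} proves this dichotomy in the form that we need. We denote the singular set by $\Sigma(u)$.

The existing theory \cite{Bow,Nys,JKO} describes $\Gamma(u)$ near regular points. To know how much of the free boundary it covers, one has to control $\Sigma(u)$. The solutions $\frac12v_n^2$ and $(-t)_+$ show that $\Sigma(u)$ can be a hypersurface. Two questions follow. What is the structure of the singular set? How small is it for a typical obstacle? The second is the counterpart of Schaeffer's conjecture for the classical obstacle problem, studied in \cite{Mon,FRS}.

\subsection{Main Results}
Throughout, Lipschitz continuity, semiconvexity and Hausdorff measures refer to the \emph{Euclidean} distance of $\R^{1+2n}$. Our first theorem applies to every solution.

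\begin{thm}\label{thm:structure}
Let $u$ solve \eqref{eq:main}.
\begin{enumerate}
\item The function $u$ is locally semiconvex in $(t,x,v)$.
\item The set $\Sigma(u)$ is closed in $D$. Near a point with blow-up \eqref{eq:poly}, it is the image of a bounded subset of $\R^d$ under a Lipschitz map, where
\[
d=2n+1-\rank A\ \text{ if }m=0,\qquad d=2n-\rank A\ \text{ if }m>0.
\]
\item The whole free boundary is countably $2n$-rectifiable, and $\mcH^{2n}(\Gamma(u)\cap K)<\infty$ for every compact $K\subset D$.
\end{enumerate}
\end{thm}

For the generic result, let $D\subset(t_0,t_1)\times\R^{2n}$ be open, with $t_0,t_1$ finite, and let $f\in C^\infty(D)$ have any sign. Let $k_1$ be a positive constant. Let $k_2,k_3,\ldots\in C_c^\infty(D)$ span a uniformly dense subspace of $C_c(D)$, and assume that $\sum_j\|k_j\|_{C^l}<\infty$ for every $l$. Any dense sequence has the last property after multiplication by small constants. Set
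\[
k_a=\sum_ja_jk_j,\qquad a\in\bbA=[-1,1]^{\mathbb N},
\]
and give $\bbA$ the product topology and the uniform product measure. Let $\mcG k$ be the convolution of $k$, extended by zero, with the fundamental solution, so that $\mcL\mcG k=-k$. Replacing $f$ by $f+k_a$ amounts to replacing the obstacle $\psi$ by $\psi+\mcG k_a$.

\begin{defn}
A family $(u_a)_{a\in\bbA}$ of continuous nonnegative functions on $D$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $u_a$ solves \eqref{eq:main} with right-hand side $f+k_a$ in $D_a=\{f+k_a>0\}$;
\item[(A2)] $a\mapsto u_a(z)$ is convex for each $z$;
\item[(A3)] $u_a-u_{a'}\le\mcG\big[(k_{a'}-k_a)^+\big]$ for all $a,a'$.
\end{enumerate}
\end{defn}

Properties (A2) and (A3) follow from the comparison principle when the initial and boundary values are held fixed. In particular, the solutions of the Cauchy problem form an admissible family; see Section \ref{sec:kinetic}. We regard $\Sigma(u_a)$ as a subset of $D_a$. We call a singular point \emph{planar} if $m=0$ and $\rank A=1$, and write $\pl(u)$ for the set of planar points. The following is our main result.

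\begin{thm}\label{thm:generic}
Let $(u_a)$ be admissible. For almost every $a\in\bbA$:
\begin{enumerate}
\item $\mcH^{2n-1}(\Sigma(u_a)\cap K)<\infty$ for every compact $K\subset D_a$;
\item every point of $\Sigma(u_a)\setminus\pl(u_a)$ has a neighborhood in which $\Sigma(u_a)$ has finite $\mcH^n$ measure.
\end{enumerate}
\end{thm}

Here ``almost every'' is in the spirit of prevalence \cite{HSY}. Singularities do not disappear under perturbation, and the exponent $n$ is optimal.

\begin{prop}\label{prop:sharp}
For every $n$ there is an admissible family with $f\equiv1$ such that $\mcH^n(\Sigma(u_a)\setminus\pl(u_a))>0$ for all $a$ in a neighborhood of $0$.
\end{prop}

When $n=1$ the two exponents in Theorem \ref{thm:generic} agree.

\begin{cor}\label{cor:one}
Let $n=1$. For almost every $a$, the free boundary of $u_a$ is a $C^{1}$ surface outside the closed set $\Sigma(u_a)$, and this set has locally finite length. At almost every time the singular points form a locally finite set.
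\end{cor}

The proofs rest on two ideas. The first is to embed $u$ in a family $u^s$ with right-hand side $f-s$, and to study the threshold
\[
T(z)=\max\{s:u^s(z)=0\}.
\]
We show that near a singular point $T$ is semiconcave. After composition with an increasing function, it is even uniformly concave along the range of $A$. Singular points are critical for $T$ in the velocity variables, so convex analysis gives their rectifiability. The coarea inequality then lowers the dimension by one for almost every $s$. This handles the planar points.

One parameter is not enough in general, as the family $(s-t)_+$ suggests. The second idea is that two solutions with the same non-planar singular point cannot differ to leading order by an affine function of $v$, because that difference would persist at all smaller scales. This imposes $n+1$ conditions on the parameters. Galilean translations act on solutions in a Lipschitz way, so these conditions depend in a Lipschitz way on the position of the point. The resulting dimension is $(2n+1)-(n+1)=n$.

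\subsection{Background on Kinetic Equations}\label{sec:kinetic}
The operator $\mcL$ commutes with left translations for the group law
\[
(t_*,x_*,v_*)\circ(t,x,v)=(t_*+t,\;x_*+x+tv_*,\;v_*+v),
\]
and it has degree two under $S_r(t,x,v)=(r^2t,r^3x,rv)$. We write
\[
Q_r=(-r^2,0]\times B_{r^3}\times B_r,\qquad Q_r(z)=z\circ Q_r,\qquad u_{z,r}=r^{-2}u(z\circ S_r\,\cdot).
\]
Blow-ups are limits of $u_{z,r}$ in $\{t\le0\}$ along sequences $r\to0$. Left translations are affine maps that preserve the velocity directions, so we may always move a given point to the origin. If $z$ has time coordinate $t$, then
\begin{equation}\label{eq:left}
(\pm\zeta)\circ z=z\pm\zeta[t],\qquad \zeta[t]=(\zeta^t,\ \zeta^x+t\zeta^v,\ \zeta^v).
\end{equation}
These translations are generated by $\partial_t$, $\partial_{x_i}$ and $X_i=\partial_{v_i}+t\partial_{x_i}$.

We use the weak maximum principle, the uniqueness of bounded solutions of the linear Cauchy problem, and three standard facts. The first follows by mollification, and the others from the representation by the fundamental solution. Here $\mu\ge0$ is a constant.
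\begin{enumerate}
\item[(L1)] If $w$ is continuous and $\mcL w\ge-\mu$ in $\{w>0\}$, then $\mcL w^+\ge-\mu$. If $\mcL w$ is bounded, then $\mcL|w|\ge\operatorname{sgn}(w)\mcL w$.
\item[(L2)] If $w\ge0$ is continuous and $\mcL w\ge-\mu$ in $Q_1$, then $\sup_{Q_{1/2}}w\le C(\|w\|_{L^1(Q_1)}+\mu)$.
\item[(L3)] If $\mcL w=g$ in $Q_1$, then a H\"older norm of $w$ in $Q_{1/2}$ is bounded by $C(\|w\|_{L^1}+\|g\|_{L^\infty})$. Each derivative of $w$ is bounded there in terms of $\|w\|_{L^1}$ and finitely many derivatives of $g$.
\end{enumerate}

We also use the solvability of the Cauchy problem \cite{DPP,Pas}. Let $h$ be bounded and locally H\"older continuous, and let $g\ge0$ be continuous with polynomial growth. Then
\begin{equation}\label{eq:cauchy}
\min\{h-\mcL u,\,u\}=0\ \text{ in }(t_0,t_1)\times\R^{2n},\qquad u(t_0,\cdot)=g,
\end{equation}
has a unique strong solution of polynomial growth. It lies below every $w\ge0$ of polynomial growth with $\mcL w\le h$ and $w(t_0,\cdot)\ge g$. Comparison with convex combinations of solutions gives (A2), and comparison with $u_{a'}+\mcG[(k_{a'}-k_a)^+]$ gives (A3).

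\subsection{Historical Results and Future Directions}
The $C^{1,1}$ regularity of solutions for the kinetic distance is due to Frentz, Nystr\"om, Pascucci and Polidoro \cite{FNPP}. Bowman \cite{Bow} showed that $\Gamma(u)$ has Lebesgue measure zero, and that it is a H\"older graph near points where the contact set is thick. Nystr\"om \cite{Nys} improved this to intrinsic $C^{1,\beta}$ regularity near regular points. For $n=1$, Jeon, Kim and Oh \cite{JKO} obtained Euclidean $C^{1,\gamma}$ regularity under a cone condition that excludes singular points. We know of no earlier dimension estimate for $\Sigma(u)$, and of no generic result for this operator.

For the Laplacian, the singular set was stratified by Caffarelli \cite{Caf}. Generic regularity was proved by Monneau \cite{Mon} in the plane and by Figalli, Ros-Oton and Serra \cite{FRS} up to dimension four; see \cite{Kim} for dimension five. For the parabolic singular set see \cite{LM,FRS2,MR}. The finer results among these rely on frequency formulas. We do not have such a formula for $\mcL$, and our proofs use none.

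Several of our tools have known sources. Section \ref{sec:blow} adapts the formulas of Weiss \cite{Wei} and Monneau \cite{Mon}, following \cite{CPS,LM,Bow}. Lemma \ref{lem:pos}(i) is Caffarelli's lemma in the form given in \cite{Bow}, and part (ii) is close to an argument of De Silva and Savin \cite{DS}. The threshold $T$ is a version of the Gittins index of optimal stopping; see \cite{BEK}. The parametrization in Section \ref{sec:rect} is Minty's \cite{Min}, used for singular sets of convex functions by Alberti \cite{Alb}. The perimeter bound goes back to Brezis and Kinderlehrer \cite{BK}. Lemma \ref{lem:sep} is an invariant cone argument of the kind used to construct stable manifolds.

Two questions remain open. For $n\ge2$ we expect the planar points to have generic dimension $n$ as well, but we prove only the bound $2n-1$. Also, we perturb the obstacle, and we do not treat perturbations of the boundary values alone.

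\subsection{Notation}
Euclidean balls of $\R^{1+2n}$ are denoted by $\mcB$, and $e_t=(1,0,0)$. For two points $z_1,z_2$ and a quantity $g$ we write $[g]=g(z_2)-g(z_1)$. We use Eilenberg's inequality \cite[2.10.25]{Fed} in the following form.
\begin{enumerate}
\item[(E)] If $E\subset\R^{1+2n}$ has $\mcH^d(E)<\infty$ and $g:E\to\R^q$ is Lipschitz, $q\le d$, then $\mcH^{d-q}(g^{-1}(b))<\infty$ for almost every $b\in\R^q$.
\end{enumerate}

\subsection{Outline of the Paper}
Section \ref{sec:reg} proves semiconvexity and a positivity lemma. Section \ref{sec:blow} shows that singular blow-ups are stable under perturbation. The threshold is studied in Section \ref{sec:thr}, and Theorem \ref{thm:structure} is proved in Section \ref{sec:rect}. Section \ref{sec:gen} contains the generic results.

\section{Regularity Estimates}\label{sec:reg}

Our starting point is the following estimate. It is stated in \cite{Bow} for $C^4$ obstacles, and every smooth $f$ is locally of the form $-\mcL\psi$ with $\psi$ smooth.

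\begin{thm}[{\cite[Theorem 1.1]{Bow}}]\label{thm:bow}
If $u$ solves \eqref{eq:main}, then $|\partial_tu|+|\nabla_xu|+|D_v^2u|$ is locally bounded. The bound depends only on the sets involved and on local bounds for $u$ and for finitely many derivatives of $f$.
\end{thm}

Let $\mcP(M)$ be the class of solutions in $Q_2$ with
\[
M^{-1}\le f\le M,\qquad |\partial_tu|+|\nabla_xu|+|D^2_vu|\le M.
\]
For $z$ in a compact set and $r$ small, $u_{z,r}$ belongs to a fixed class $\mcP(M)$, and $|\nabla_xu_{z,r}|\le Mr$. If $u(z)=0$, then also $u_{z,r}\le M(|t|+r|x|+|v|^2)$.

We will use the barrier $\varphi=|v|^2-t+|x|^2$. It satisfies $\mcL\varphi\le2n+3$ in $Q_1$ and $\varphi\ge2^{-6}$ on the parabolic boundary $\partial_pQ_{1/2}$. The maximum principle for $u_{z,r}-c\varphi$ in $\{u_{z,r}>0\}$ gives the usual nondegeneracy:
\begin{equation}\label{eq:nd}
\sup_{Q_r(z)}u\ge cr^2\qquad\text{for }z\in\overline{\{u>0\}}.
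\end{equation}

\begin{lem}\label{lem:layer}
There is a modulus $\omega$, depending only on $n$ and $M$, such that $|\{0<u<\delta\}\cap Q_1|\le\omega(\delta)$ for all $u\in\mcP(M)$.
\end{lem}

\begin{proof}
Otherwise there are $u_j\in\mcP(M)$ and $\delta_j\to0$ with $|\{0<u_j<\delta_j\}\cap Q_1|\ge\eps>0$. Each $u_j$ is nonnegative and is small somewhere in $Q_1$, so the $u_j$ are bounded and uniformly Lipschitz in $Q_1$. Let $u$ be a uniform limit. It inherits the derivative bounds, hence $\mcL u=0$ almost everywhere on $\{u=0\}$. Since $f_j\chi_{\{u_j>0\}}\to\mcL u$ weakly-$*$ and $f_j\ge1/M$, we get
\[
|\{u_j>0\}\cap\{u=0\}\cap Q_1|\to0.
\]
On $\{u>0\}$ the functions $\chi_{\{u_j<\delta_j\}}$ tend to zero pointwise. This is a contradiction.
\end{proof}

The same argument shows that \eqref{eq:main} is preserved under uniform limits of $u$ and $f$ in $\mcP(M)$.

\begin{lem}\label{lem:pos}
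Let $u\in\mcP(M)$, and let $h$ be continuous in $Q_1$ with $h\ge0$ on $\{u=0\}$.
\begin{enumerate}
\item[(i)] There is $\eps_0(n,M)>0$ such that, if $\mcL h\le1/(2M)$ in $\{u>0\}$ and $h\ge u-\eps_0$ in $Q_{1/2}$, then $h(0)\ge u(0)$.
\item[(ii)] Assume that $u\le M$ in $Q_1$. For each $K$ there is $\delta(n,M,K)>0$ such that $h(0)\ge0$ whenever
\[
\mcL h\le\delta\ \text{ in }\{u>0\},\qquad h\ge-K\ \text{ in }Q_1,\qquad h\ge1\ \text{ on }\{u\ge\delta\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $c=1/(2M(2n+3))$ and $\eps_0=2^{-6}c$. The function $h-u+c\varphi$ is a supersolution in $\{u>0\}$. It is nonnegative on $\{u=0\}$ and on $\partial_pQ_{1/2}$, and therefore at the origin.

(ii) By (L1), $\mcL h^-\ge-\delta$ in $Q_1$. Moreover $h^-\le K$, and $h^-$ vanishes outside $\{0<u<\delta\}$. Lemma \ref{lem:layer} and (L2) give $h^-\le C(K\omega(\delta)+\delta)$ in $Q_{1/2}$. Thus $Mh\ge u$ on $\{u\ge\delta\}$, and $Mh-u\ge-CM(K\omega(\delta)+\delta)-\delta$ in the rest of $Q_{1/2}$. For small $\delta$, part (i) applies to $Mh$.
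\end{proof}

\begin{defn}
A \emph{monotone family} is a function $U(z,s)=u^s(z)$, with $s$ in an open interval, such that $u^s$ solves \eqref{eq:main} with right-hand side $f-s>0$, the map $s\mapsto U(z,s)$ is convex, and $0\le u^{s'}-u^s\le C(s'-s)$ for $s\le s'$.
\end{defn}

\begin{lem}\label{lem:embed}
Near any point of $D$, a solution $u$ is the member $u^0$ of a monotone family.
\end{lem}

\begin{proof}
Take $0\le\eta\in C_c^\infty(D)$ equal to $1$ near the point, and set $h=\eta f+u\mcL\eta+2\nabla_v\eta\cdot\nabla_vu$. This function has compact support, and it is H\"older continuous by Theorem \ref{thm:bow}. Since $\mcL(\eta u)=h-\eta f\chi_{\{u=0\}}$, the function $\eta u$ solves \eqref{eq:cauchy} with $g=0$ in a large strip. Let $u^s$ solve the same problem with $h-s$ in place of $h$. Comparison gives the required dependence on $s$, and $h=f$ near the point.
\end{proof}

For a monotone family define the second differences
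\[
\Delta_{\zeta,\sigma}U(z,s)=\tfrac12\big(U(\zeta\circ z,s+\sigma)+U((-\zeta)\circ z,s-\sigma)\big)-U(z,s).
\]
Put $\bar u=\frac12(u^{s+\sigma}+u^{s-\sigma})$ and $\hat u=\frac12(u^{s+\sigma}-u^{s-\sigma})$. Convexity in $s$ gives $\bar u\ge u^s$. By \eqref{eq:left},
\begin{equation}\label{eq:split}
\Delta_{\zeta,\sigma}U(z,s)\ge\tfrac12\big(\bar u(z+\zeta[t])+\bar u(z-\zeta[t])\big)-\bar u(z)+\tfrac12\big(\hat u(z+\zeta[t])-\hat u(z-\zeta[t])\big).
\end{equation}
We have $|\hat u|\le C|\sigma|$, and $\mcL\hat u=-\sigma$ where both $u^{s\pm\sigma}$ are positive.

\begin{prop}\label{prop:semi}
A monotone family is locally semiconvex in $(z,s)$.
\end{prop}

\begin{proof}
Fix a ball $\mcB\Subset D$ and $s$ in a compact interval. Let $\rho^2=|\zeta|^2+\sigma^2>0$ be small, and set $w=\rho^{-2}(\Delta_{\zeta,\sigma}U(\cdot,s))^-$. By \eqref{eq:left}, it suffices to bound $w$ locally in $\mcB$, independently of $(\zeta,\sigma)$.

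The function $w$ vanishes on $\{u^s=0\}$. Since $\mcL u^{s\pm\sigma}\le f-s\mp\sigma$, left invariance gives $\mcL\Delta_{\zeta,\sigma}U\le C\rho^2$ in $\{u^s>0\}$. Hence $\mcL w\ge-C$ by (L1).

Next we claim that, for some $N=N(n)\ge1$,
\begin{equation}\label{eq:bulk}
w\le Cb^{-N}\quad\text{on }\{u^s\ge b\},\qquad0<b<1.
\end{equation}
As $U$ is Lipschitz, it is positive in a Euclidean ball of radius $cb$ around such a point $(z,s)$. If $\rho\ge c'b$, the Lipschitz bound gives $w\le C/b$. If $\rho<c'b$ with $c'$ small, then (L3) gives $|D^2\bar u|\le Cb^{-N}$ and $|\nabla\hat u|\le Cb^{-N}|\sigma|$ on the segment joining $z\pm\zeta[t]$. Then \eqref{eq:split} gives \eqref{eq:bulk}.

Let $d(z)=\operatorname{dist}(z,\partial\mcB)$ and $\Theta=\sup_{\mcB}d^{2N}w$, which is finite. For $z\in\mcB$ take $r=c\,d(z)$, with $c$ so small that $d\ge d(z)/2$ in $Q_r(z)$. By (L2), Lemma \ref{lem:layer} and \eqref{eq:bulk},
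\[
w(z)\le C\fint_{Q_r(z)}w+C\le C\omega(\delta)\sup_{Q_r(z)}w+C(\delta r^2)^{-N}.
\]
Thus $\Theta\le C2^{2N}\omega(\delta)\Theta+C_\delta$. Choosing $\delta$ small bounds $\Theta$.
\end{proof}

\section{Blow-ups and the Singular Set}\label{sec:blow}

\begin{prop}\label{prop:stable}
At each $z\in\Gamma(u)$, either all blow-ups are half-space solutions, or there is a unique blow-up $p_z$ and it has the form \eqref{eq:poly}.

Suppose moreover that $u_j\to u$ locally uniformly, that the right-hand sides converge in $C^\infty_{\rm loc}$, and that $\Sigma(u_j)\ni z_j\to z\in D$. Then $z\in\Sigma(u)$, and $(u_j)_{z_j,r_j}\to p_z$ locally uniformly in $\{t\le0\}$ for every sequence $r_j\to0$. In particular $p_{z_j}\to p_z$.
\end{prop}

\begin{proof}
Normalize so that $z=0$ and $f(0)=1$. Let $W(t,v)=\eta(v)u(t,0,v)$, where $\eta$ is a cutoff equal to $1$ near $0$. This function is Lipschitz in $t$ and $C^{1,1}$ in $v$. Where $\eta=1$ locally and $u>0$, we have $\Delta W-\partial_tW=f+v\cdot\nabla_xu$. Theorem \ref{thm:bow} therefore gives
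\[
\Delta W-\partial_tW=\chi_{\{W>0\}}+O(|t|+|v|)\qquad\text{almost everywhere.}
\]
Put $V(\tau,\xi)=e^\tau W(-e^{-\tau},e^{-\tau/2}\xi)$ and $d\gamma=(4\pi)^{-n/2}e^{-|\xi|^2/4}d\xi$. The operator $\mathcal A=\Delta-\frac12\xi\cdot\nabla+1$ is symmetric in $L^2(\gamma)$, whose norm we denote by $\|\cdot\|$. We have $0\le V\le C(1+|\xi|^2)$ and
\[
\partial_\tau V=\mathcal AV-\chi_{\{V>0\}}-R,\qquad\|R\|\le Ce^{-\tau/2}.
\]
Let $\mathcal E(V)=\int(\frac12|\nabla V|^2-\frac12V^2+V)\,d\gamma$. Since $\partial_\tau V=0$ almost everywhere on $\{V=0\}$,
\begin{equation}\label{eq:weiss}
\frac{d}{d\tau}\mathcal E(V)=-\int(\partial_\tau V+R)\,\partial_\tau V\,d\gamma\le-\tfrac12\|\partial_\tau V\|^2+Ce^{-\tau}.
\end{equation}
So $\mathcal E(V)$ has a limit, and $\int^\infty\|\partial_\tau V\|^2d\tau<\infty$.

Blow-ups are independent of $x$ because $|\nabla_xu_{0,r}|\le Mr$. They solve the parabolic obstacle problem, are nonzero by \eqref{eq:nd}, and are homogeneous of degree two by \eqref{eq:weiss}. By \cite{CPS} (see also \cite[Section 5]{Bow}), such a solution with quadratic growth is a half-space solution or a polynomial \eqref{eq:poly}. Its energy is $\frac12\int V\,d\gamma$, which equals $\frac14$ in the first case and $\frac12$ in the second. Hence all blow-ups have the same type, and singular points are characterized by
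\begin{equation}\label{eq:high}
\mathcal E(V(\tau))\ge\tfrac12-Ce^{-\tau}\qquad\text{for all }\tau\ge\tau_*.
\end{equation}
The constants $C$ and $\tau_*$ are uniform along the sequence in the statement. Both \eqref{eq:nd} and \eqref{eq:high} pass to the limit, so the limit point $z$ is singular.

Now consider a singular point. Let $P=p(-1,\cdot)$ for any normalized polynomial $p$ of the form \eqref{eq:poly}, and let $w=V-P$. Since $\mathcal AP=1$, we have
\[
\partial_\tau w=\mathcal Aw+\chi_{\{V=0\}}-R,\qquad\int w\mathcal Aw\,d\gamma=1-2\mathcal E(V).
\]
On $\{V=0\}$ we have $w=-P\le0$. So \eqref{eq:high} gives $\frac{d}{d\tau}\|w\|^2\le Ce^{-\tau/2}$, and
\begin{equation}\label{eq:monneau}
\|V(\tau)-P\|^2\le\|V(\tau_0)-P\|^2+Ce^{-\tau_0/2}\qquad\text{for }\tau\ge\tau_0\ge\tau_*.
\end{equation}
Apply this to $u_j$ at $z_j$, with $p$ a blow-up of $u$ at $z$. Let $j\to\infty$, and then let $\tau_0\to\infty$ along the sequence that produces $p$. Every limit of $(u_j)_{z_j,r_j}$ is independent of $x$, and we find that it equals $p$. The case $u_j=u$, $z_j=z$ gives uniqueness. Choosing $r_j$ small enough gives $p_{z_j}\to p_z$.
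\end{proof}

\section{The Threshold Function}\label{sec:thr}

Let $U$ be a monotone family, and suppose that $0\in\Sigma(u^0)$ has blow-up $p=-mt+\frac12Av\cdot v$. Put $q=\rank A$. Write $z=(y,\nu)$, where $\nu$ is the orthogonal projection of $v$ on the range of $A$, and $y\in\R^{2n+1-q}$ collects the other coordinates. Split an increment as $\zeta=(\zeta^y,\zeta^\nu)$ in the same way.

\begin{prop}\label{prop:T}
There are a ball $\mcB$ centered at $0$, constants $c,C,\kappa>0$, and a Lipschitz function $T$ on $\mcB$ with $T(0)=0$ and $4\kappa|T|\le1$, such that:
\begin{enumerate}
\item[(a)] $\{u^s=0\}\cap\mcB=\{T\ge s\}$, and hence $\Gamma(u^s)\cap\mcB\subset\{T=s\}$;
\item[(b)] if $m>0$, then $\partial_tT\ge c$;
\item[(c)] with $\Phi=-T+\kappa T^2$, the function $\Phi+C|y|^2-c|\nu|^2$ is convex.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a comparison principle.} By Theorem \ref{thm:bow} and Proposition \ref{prop:semi}, there is $L\ge1$ such that near the origin
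\[
|U(\zeta\circ z,s+\sigma)-U(z,s)|\le L(|\zeta|+|\sigma|),\qquad\Delta_{\zeta,\sigma}U\ge-L(|\zeta|^2+\sigma^2).
\]
We take $L$ so large that the first and second differences of $f$ are bounded in absolute value by $L|\zeta|$ and $L|\zeta|^2$. Choose $\alpha\in(0,1]$ with $A\nu\cdot\nu\ge8\alpha|\nu|^2$ on the range of $A$, and with $m\ge4\alpha$ if $m>0$. Put $K=2L/\alpha$, and let $\delta$ be given by Lemma \ref{lem:pos}(ii). None of these constants depends on the scale $r$ that we choose next.

As $r\to0$, the functions $u^0_{0,r}$ converge to $p$ uniformly on $\overline{Q_2}$. By (L3) they converge in $C^2$ on $\overline{Q_1}\cap\{p\ge\delta/2\}$. The operators $\partial_t$ and $X_iX_j$ have degree two, and $X_iX_jp=A_{ij}$. We can therefore fix $r$ with $Kr^2\le\delta$, and an open neighborhood $O$ of $\overline{Q_r}\cap\{u^0\ge\delta r^2\}$, such that for all small $|s|$ the function $u^s$ is positive on $\overline O$ and
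\begin{equation}\label{eq:O}
\sum_{i,j}\nu_i\nu_jX_iX_ju^s\ge6\alpha|\nu|^2,\qquad\partial_tu^s\le-2\alpha\ \ (\text{if }m>0)\qquad\text{in }O.
\end{equation}
Here $\nu$ is any vector in the range of $A$. For $(z,s)$ close to $(0,0)$, the sets $Q_r(z)\cap\{u^s\ge\delta r^2\}$ lie in a fixed compact set $O'\subset O$. For small $s\le s'$, the difference $u^{s'}-u^s$ is nonnegative and satisfies $\mcL(u^{s'}-u^s)=-(s'-s)$ in $O$. Comparison with a rescaling of $\varphi$ gives
\begin{equation}\label{eq:gain}
u^{s'}-u^s\ge c_r(s'-s)\qquad\text{on }O'.
\end{equation}

Now let $(z,s_*)$ be close to $(0,0)$, let $\lambda>0$, and let $w\ge0$ be continuous. Lemma \ref{lem:pos}(ii), applied to $u^{s_*}_{z,r}$ and $h=\lambda^{-1}(w-u^{s_*})(z\circ S_r\,\cdot)$, gives
\begin{equation}\label{eq:transfer}
\left.\begin{array}{ll}
\mcL w\le f-s_*+K\lambda&\text{in }Q_r(z)\\
w\ge u^{s_*}-K\lambda&\text{in }Q_r(z)\\
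w\ge u^{s_*}+\lambda&\text{in }Q_r(z)\cap O'
\end{array}\right\}\quad\Longrightarrow\quad w(z)\ge u^{s_*}(z).
\end{equation}
In the remaining steps all points, parameters and increments are small in terms of $r$.

\emph{Step 2: proof of (a).} Take $w=u^s(\zeta\circ\cdot)$, $\lambda=|\zeta|$ and $s_*=s-C_0|\zeta|$, where $c_rC_0=L+1$. The hypotheses of \eqref{eq:transfer} hold by \eqref{eq:gain}. Hence
\begin{equation}\label{eq:lip}
u^s(\zeta\circ z)=0\quad\Longrightarrow\quad u^{s-C_0|\zeta|}(z)=0.
\end{equation}
Since $u^0(0)=0$, we get $u^s(z)=0$ for $s\le-C|z|$. If $u^s(z)=0$ for some $s>C|z|$, then \eqref{eq:lip} forces $u^0$ to vanish near $0$, which is false. Thus $T(z)=\max\{s:u^s(z)=0\}$ is well defined near $0$, and $T(0)=0$. It is Lipschitz by \eqref{eq:lip}, and (a) follows from monotonicity in $s$.

\emph{Step 3: proof of (b).} For $\tau>0$ take $w=u^s(\cdot-\tau e_t)$, $\lambda=\alpha\tau$ and $s_*=s+\alpha\tau/L$. Then $\mcL w\le f-s_*+2L\tau$ and $w\ge u^{s_*}-2L\tau$. On $O'$, \eqref{eq:O} gives $w\ge u^s+2\alpha\tau\ge u^{s_*}+\lambda$. Applying \eqref{eq:transfer} with $s=T(z-\tau e_t)$, we obtain $T(z)\ge T(z-\tau e_t)+\alpha\tau/L$.

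\emph{Step 4: proof of (c).} Put $\beta^2=|\zeta^y|^2+\sigma^2$ and $\rho^2=|\zeta^\nu|^2+\beta^2$, and let
\[
w=u^s+\Delta_{\zeta,\sigma}U(\cdot,s)\ge0.
\]
Near $O'$, the derivatives of $\bar u$ up to order three are bounded by $C_r$, and $|\nabla\hat u|\le C_r|\sigma|$. Taylor's formula in \eqref{eq:split}, together with \eqref{eq:O}, gives on $O'$
\[
w-u^s\ge3\alpha|\zeta^\nu|^2-C_r\big(|\zeta^\nu|\beta+\beta^2+\rho^3\big)\ge2\alpha|\zeta^\nu|^2-C_r'\beta^2.
\]
Choose $C_1$ with $c_rC_1=C_r'+\alpha$, and set
\[
s_*=s+\frac\alpha L|\zeta^\nu|^2-C_1\beta^2,\qquad\lambda=\alpha\rho^2.
\]
We have $u^s-u^{s_*}\ge-\alpha|\zeta^\nu|^2$ everywhere. By \eqref{eq:gain}, $u^s-u^{s_*}\ge c_rC_1\beta^2-\alpha|\zeta^\nu|^2$ on $O'$. Therefore $w\ge u^{s_*}+\lambda$ on $O'$, while $w\ge u^{s_*}-2L\rho^2$ and $\mcL w\le f-s_*+2L\rho^2$ in $Q_r(z)$. By \eqref{eq:transfer}, $w(z)\ge u^{s_*}(z)$.

Let $z_1,z_2$ be near $0$, with midpoint $z$. Choose $\zeta,s,\sigma$ so that
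\[
z_2=\zeta\circ z,\qquad z_1=(-\zeta)\circ z,\qquad T(z_2)=s+\sigma,\qquad T(z_1)=s-\sigma.
\]
Then $w(z)=0$, so $T(z)\ge s_*$. By \eqref{eq:left}, $\zeta^\nu=[\nu]/2$ and $|\zeta^y|\le C(|[y]|+|t|\,|[\nu]|)$, where $t$ is the time coordinate of $z$. In a small enough ball the term containing $t$ is absorbed, and we get
\[
T(z)\ge s+c_2|[\nu]|^2-C_2\big(|[y]|^2+[T]^2\big).
\]
Let $\kappa=6C_2$ and $g(s)=-s+\kappa s^2$, so that $-\frac32\le g'\le-\frac12$ for $4\kappa|s|\le1$. Shrinking the ball again,
\[
\Phi(z)\le g(s)-\tfrac{c_2}2|[\nu]|^2+\tfrac32C_2\big(|[y]|^2+[T]^2\big),\qquad g(s)=\tfrac12\big(\Phi(z_1)+\Phi(z_2)\big)-\tfrac\kappa4[T]^2.
\]
The terms in $[T]^2$ cancel. Hence $\Phi+6C_2|y|^2-2c_2|\nu|^2$ is continuous and midpoint convex, and so it is convex.
\end{proof}

\section{Rectifiability of the Free Boundary}\label{sec:rect}

\begin{prop}\label{prop:rect}
In the setting of Proposition \ref{prop:T}, the set $E=\mcB\cap\bigcup_s\Sigma(u^s)$ is a Lipschitz image of a bounded subset of $\R^{2n+1-q}$. If $m>0$ and $\mcB$ is small enough, then $\mcB\cap\Sigma(u^0)$ is a Lipschitz image of a bounded subset of $\R^{2n-q}$.
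\end{prop}

\begin{proof}
Let $z_1\in\mcB\cap\Sigma(u^s)$, so that $T(z_1)=s$. By Proposition \ref{prop:T}(c), the one-sided derivative $e\mapsto\Phi'(z_1;e)$ exists and is sublinear.

Suppose that $\Phi'(z_1;e)<0$ for a velocity direction $e$ in the range of $A$. Since $\Phi$ is Lipschitz, $\Phi<\Phi(z_1)$ on a truncated Euclidean cone around $e$ with vertex $z_1$. There $T>s$, so $u^s=0$. For bounded $(t,x,v)$,
\[
z_1\circ S_r(t,x,v)=z_1+(0,0,rv)+O(r^2).
\]
If $v$ is near $e$ and $r$ is small, this point lies in the cone. Then the polynomial $p_{z_1}$ vanishes on an open set, which is impossible.

So $\Phi'(z_1;\cdot)\ge0$ on the range of $A$. By the Hahn--Banach theorem there is a linear functional below $\Phi'(z_1;\cdot)$ that vanishes on this range. We identify it with a vector $\xi(z_1)\in\R^{2n+1-q}$, and $|\xi(z_1)|\le C$. Convexity gives
\begin{equation}\label{eq:support}
[\Phi]\ge\xi(z_1)\cdot[y]-C|[y]|^2+c|[\nu]|^2\qquad\text{for all }z_2\in\mcB.
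\end{equation}
If $z_2\in E$ too, we add the inequality with the two points exchanged. With $\pi=\xi+(2C+1)y$, the result is
\[
|[y]|^2+2c|[\nu]|^2\le[\pi]\cdot[y].
\]
Hence $|z_2-z_1|\le C|[\pi]|$. The bounded map $\pi:E\to\R^{2n+1-q}$ therefore has a Lipschitz inverse.

Now let $m>0$. Write $y=(t,\hat y)$ and $\xi=(\xi^t,\hat\xi)$. Proposition \ref{prop:T}(b) gives $\xi^t\le\Phi'(z_1;e_t)\le-c$. Put $\theta=\hat\xi/|\xi^t|$. For $z_1,z_2\in\mcB\cap\Sigma(u^0)$ we have $[\Phi]=0$. Dividing \eqref{eq:support} by $|\xi^t|$, and exchanging the points, we find
\[
\theta(z_1)\cdot[\hat y]-C|[y]|^2+c|[\nu]|^2\le[t]\le\theta(z_2)\cdot[\hat y]+C|[y]|^2-c|[\nu]|^2.
\]
In a small ball this implies $|[t]|\le C|[\hat y]|$, and then $2c|[\nu]|^2\le[\theta]\cdot[\hat y]+C|[\hat y]|^2$. We conclude as before, using the map $\theta+(C+1)\hat y$ with values in $\R^{2n-q}$.
\end{proof}

\begin{cor}\label{cor:line}
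Let $U$ be a monotone family. For almost every $s$, each point of $\Sigma(u^s)$ whose blow-up has $A\ne0$ has a neighborhood in which $\Sigma(u^s)$ has finite $\mcH^{2n-1}$ measure.
\end{cor}

\begin{proof}
Center the construction at such a pair $(z,s)$. Since $q\ge1$, the set $E$ of Proposition \ref{prop:rect} has finite $\mcH^{2n}$ measure. Each set $\mcB\cap\Sigma(u^{s'})$ lies in a level set of $T|_E$, so (E) bounds it for almost every $s'$. Countably many such balls cover all the points in question.
\end{proof}

We also need a Euclidean statement at regular points.

\begin{lem}\label{lem:regular}
Near a regular point, $u$ is nondecreasing along an open cone of directions in $\R^{1+2n}$ whose axis is a velocity direction. In particular, $\Gamma(u)$ is a Lipschitz graph there, with $\{u>0\}$ on one side and $\{u=0\}$ on the other.
\end{lem}

\begin{proof}
Let the point be $0$, and suppose that $u_r:=u_{0,r}\to u_0=\frac12f(0)(v_n)_+^2$ along a sequence. By Theorem \ref{thm:bow} the gradients in $v$ converge uniformly as well, and $\partial_{v_n}u_0\ge u_0$ in $Q_1$. For small $r$ in the sequence we therefore have $\partial_{v_n}u_r\ge u_r-\eps_0/2$ in $Q_{1/2}(z)$, for all $z$ near $0$.

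Let $|\zeta-(0,0,e_n)|\le\eps$ and $0<\lambda\le\eps$, and put $h=\lambda^{-1}\big(u_r((\lambda\zeta)\circ\cdot)-u_r\big)$. Then $h\ge0$ on $\{u_r=0\}$, and $\mcL h\le Cr$ in $\{u_r>0\}$. Since $|\nabla_xu_r|\le Mr$, we also have $h\ge\partial_{v_n}u_r-C(\eps+r)$. For small $r$ and $\eps$, Lemma \ref{lem:pos}(i) gives $h(z)\ge0$. By \eqref{eq:left}, this is the asserted monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Lemma \ref{lem:embed}, part (1) follows from Proposition \ref{prop:semi}, and part (2) from Propositions \ref{prop:stable} and \ref{prop:rect}. Since $d\le2n$, the closed set $\Sigma(u)$ is rectifiable with locally finite $\mcH^{2n}$ measure. By Lemma \ref{lem:regular}, the regular set is rectifiable, and on it $\mcH^{2n}$ agrees with the perimeter measure of $\{u>0\}$. It remains to show that $\chi=\chi_{\{u>0\}}$ is locally of bounded variation.

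Let $w=u(\zeta\circ\cdot)-u$. Then $\mcL w=f(\chi(\zeta\circ\cdot)-\chi)+O(|\zeta|)$. Where the difference of characteristic functions is nonzero, it has the sign of $w$. By (L1),
\[
\mcL|w|\ge f\,|\chi(\zeta\circ\cdot)-\chi|-C|\zeta|.
\]
Test this against a cutoff and use $|w|\le C|\zeta|$. We get $\|\chi(\zeta\circ\cdot)-\chi\|_{L^1(K)}\le C_K|\zeta|$ on compact sets $K$. So $\partial_t\chi$, $\partial_{x_i}\chi$ and $X_i\chi$ are Radon measures, and these vector fields span $\R^{1+2n}$.
\end{proof}

The dimensions in Theorem \ref{thm:structure}(2) are attained. If $m=0$, take $u=p$. If $m>0$, solve \eqref{eq:cauchy} with constant right-hand side and datum $p(-1,\cdot)$ at time $-1$. The solution equals $p$ for $t\le0$, so its singular set contains $\{0\}\times\R^n\times\ker A$.

\section{Generic Regularity}\label{sec:gen}

Fix a non-planar polynomial $p$ of the form \eqref{eq:poly}, and let $Z=\{p=0\}\cap\{t<0\}$. Either $Z$ is empty, or $m=0$ and $\rank A\ge2$. In both cases linear equations do not see $Z$.

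\begin{lem}\label{lem:remove}
Let $O\subset\{t<0\}$ be open. Let $w_j$ be locally uniformly bounded in $O$, and let $g_j\to g$ locally uniformly. Suppose that, on each open set compactly contained in $O\setminus Z$, we have $\mcL w_j=g_j$ for large $j$. Then a subsequence converges almost everywhere to a solution of $\mcL w=g$ in all of $O$.
\end{lem}

\begin{proof}
By (L3), a subsequence converges locally uniformly in $O\setminus Z$ to a solution $w$ there. Suppose that $Z\ne\emptyset$, and let $\Pi$ be the orthogonal projection on a two-dimensional subspace of the range of $A$. Then $Z\subset\{\Pi v=0\}$. Take a smooth $\eta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\eta_\rho=\eta(\log|\Pi v|/\log\rho)$. As $\rho\to0$, we have $\eta_\rho\to1$, $\nabla_v\eta_\rho\to0$ and $\Delta_v\eta_\rho\to0$ in $L^1_{\rm loc}$. These cutoffs vanish near $Z$ and do not depend on $(t,x)$. Multiply any test function by $\eta_\rho$ and let $\rho\to0$. Since $w$ is locally bounded, the equation holds across $Z$.
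\end{proof}

For $b=(b_0,b')\in\R\times\R^n$, write $\ell_b=b_0+b'\cdot v$ and $|b|=|b_0|+|b'|$. Note that $\mcL\ell_b=0$.

\begin{lem}\label{lem:sep}
There are $\eta_0=\eta_0(n)\in(0,1)$ and $\eps=\eps(n,p)>0$ with the following property. Let $u,u'$ be solutions in $Q_1$, with right-hand sides $f,f'$, such that
\[
|u_{0,r}-p|+|u'_{0,r}-p|\le\eps\quad\text{in }Q_1,\qquad\text{for all }0<r\le1.
\]
If
\begin{equation}\label{eq:cone}
\fint_{Q_1}|u-u'-\ell_b|\le\eta_0|b|\qquad\text{and}\qquad\sup_{Q_1}|f-f'|\le\eps|b|,
\end{equation}
then $b=0$.
\end{lem}

\begin{proof}
We claim that for some $\theta=\theta(n)\le1/4$ and all small $\eps$, condition \eqref{eq:cone} with $b\ne0$ implies the same condition for $u_{0,\theta},u'_{0,\theta}$ and some $b^*$ with $|b^*|\ge2|b|$.

Suppose not, and take counterexamples with $\eps_j\to0$. We may assume that $b_j/|b_j|\to b$. Put $w_j=(u_j-u_j')/|b_j|$. Where $w_j>0$ we have $u_j>0$, so $\mcL w_j\ge-\eps_j$ there. By symmetry and (L1), $\mcL|w_j|\ge-2\eps_j$. Then \eqref{eq:cone} and (L2) show that $w_j$ is bounded in $Q_{1/2}$. Both solutions are positive on $\{p>\eps_j\}$, so $|\mcL w_j|\le\eps_j$ there. By Lemma \ref{lem:remove}, a subsequence converges in $L^1(Q_{1/2})$ to a solution of $\mcL w=0$.

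We have $\|w-\ell_b\|_{L^1(Q_{1/2})}\le C\eta_0$. Let $\ell_{\tilde b}$ be the first-order Taylor polynomial in $v$ of $w-\ell_b$ at the origin. By (L3), there is $C_0=C_0(n)\ge1$ such that
\[
|\tilde b|\le C_0\eta_0,\qquad|w-\ell_{b+\tilde b}|\le C_0\eta_0\theta^2\ \text{ in }Q_\theta\quad(\theta\le1/4).
\]
Fix $\eta_0\le1/(2C_0)$ and $\theta=1/(4C_0)$. Define $b^*$ by $\ell_{b^*}=\theta^{-2}\ell_{b+\tilde b}\circ S_\theta$. Then $|b^*|\ge1/(2\theta)=2C_0$, and
\[
\fint_{Q_1}|\theta^{-2}w_j\circ S_\theta-\ell_{b^*}|\le C_0\eta_0+o(1)\le\eta_0|b^*|
\]
for large $j$. The second inequality in \eqref{eq:cone} persists under rescaling. So $|b_j|b^*$ satisfies the claim for the $j$-th pair, which is a contradiction.

We may take $\eta_0$ so small that $\fint_{Q_1}|\ell_b|\ge2\eta_0|b|$ for all $b$. Then \eqref{eq:cone} implies $\eta_0|b|\le\fint_{Q_1}|u-u'|\le\eps$. If $b\ne0$, iterating the claim gives $2^i\eta_0|b|\le\eps$ for every $i$, which is impossible.
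\end{proof}

Now let $(u_a)$ be admissible, and put
\[
\mathcal I=\{(a,z):z\in\Sigma(u_a)\}.
\]
If $a_j\to a$ in $\bbA$, then $k_{a_j}\to k_a$ in every $C^l$ norm, and $u_{a_j}\to u_a$ uniformly by (A3). So Proposition \ref{prop:stable} applies along $\mathcal I$.

\begin{prop}\label{prop:graph}
Let $(a^0,z^0)\in\mathcal I$ be non-planar. There are a neighborhood $\mathcal N$ of $(a^0,z^0)$, a constant $C$, and an injective linear map $J$ from $\R^{n+1}$ to the finitely supported sequences, such that
\[
(a,z),\ (a+Jb,z')\in\mathcal I\cap\mathcal N\quad\Longrightarrow\quad|b|\le C|z-z'|.
\]
\end{prop}

\begin{proof}
Translate so that $z^0=0$, and let $p$ be the blow-up there. Fix $\eta\in C_c^\infty(\R^{1+2n})$ equal to $1$ near $\overline{Q_1}$, and put $K_b=\mcL(\eta\ell_b)$. For small $r$ the function $K_b\circ S_{1/r}$ is supported in $D$. By density there is a linear map $J_r$, with values in the finitely supported sequences, such that
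\begin{equation}\label{eq:approx}
\|k_{J_rb}-K_b\circ S_{1/r}\|_{L^\infty(D)}\le r^3|b|.
\end{equation}
We show that the estimate holds with $J=J_r$ for some $r$. Injectivity then follows by taking $a=a^0$ and $z=z'=0$.

If the estimate fails for every $r$, we find $r_j\to0$ and points $(a_j,z_j)$ and $(a_j',z_j')$ of $\mathcal I$ such that $a_j'=a_j+J_{r_j}b_j$, $b_j\ne0$, and
\[
a_j,a_j'\to a^0,\qquad|z_j|+|z_j'|\le r_j^4,\qquad|z_j-z_j'|\le r_j^3|b_j|.
\]
We may assume that $b_j/|b_j|\to b$. Set
\[
u_j=(u_{a_j})_{z_j,r_j},\qquad u_j'=(u_{a_j'})_{z_j',r_j},\qquad w_j=\frac{u_j'-u_j}{|b_j|}.
\]
By Proposition \ref{prop:stable}, $u_j$ and $u_j'$ converge to $p$ locally uniformly in $\{t\le0\}$. So do their rescalings by any factors in $(0,1]$. Thus, for large $j$, this pair satisfies the first hypothesis of Lemma \ref{lem:sep}.

By the Lipschitz bound of Theorem \ref{thm:bow}, replacing $z_j'$ by $z_j$ in the definition of $u_j'$ changes $w_j$ by $O(r_j)$ on bounded sets. From (A3), \eqref{eq:approx} and the scaling of $\mcG$,
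\[
|u_{a_j'}-u_{a_j}|\le r_j^2\,(\mcG|K_{b_j}|)\circ S_{1/r_j}+Cr_j^3|b_j|.
\]
Since $S_{1/r_j}z_j\to0$, we conclude that $|w_j|\le\mcG|K_b|+o(1)$ locally uniformly. The function $\mcG|K_b|$ is bounded and vanishes for very negative times.

Let $g_j$ be the difference of the right-hand sides of $u_j'$ and $u_j$, divided by $|b_j|$. The functions $f+k_{a_j}$ are uniformly Lipschitz near $0$, so \eqref{eq:approx} gives $g_j\to K_b$ locally uniformly. On compact subsets of $\{t<0\}\setminus Z$, both solutions are eventually positive, and there $\mcL w_j=g_j$. By Lemma \ref{lem:remove}, a subsequence of $w_j$ converges to a bounded solution of $\mcL w=K_b$ in $\{t<0\}$ that vanishes for very negative times. By uniqueness, $w=\eta\ell_b$.

In $Q_1$ we have $w=\ell_b$ and $K_b=0$. Hence $w_j\to\ell_b$ in $L^1(Q_1)$ and $g_j\to0$ uniformly in $Q_1$. For large $j$, the pair $u_j',u_j$ then satisfies \eqref{eq:cone} with the nonzero vector $|b_j|b$. This contradicts Lemma \ref{lem:sep}.
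\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $(a^0,z^0)\in\mathcal I$. Take a small closed product neighborhood $N\times\overline\mcB$ of this point on which $f+k_a>0$. By Proposition \ref{prop:stable}, $\mathcal I\cap(N\times\overline\mcB)$ is compact. For every $d$ the function
\[
H_d(a)=\mcH^d(\Sigma(u_a)\cap\overline\mcB),\qquad a\in N,
\]
is Borel. Indeed, the approximating measures $\mcH^d_\delta$, computed with finite open covers, are upper semicontinuous in $a$.

Suppose first that $z^0$ is not planar. Take the neighborhood inside the one given by Proposition \ref{prop:graph}, and fix $a\in N$. Let $E$ be the set of $z\in\overline\mcB$ that belong to $\Sigma(u_{a+Jb})$ for some $b$ with $a+Jb\in N$. By that proposition, $b$ is determined by $z$ and is a Lipschitz function on $E$. Since $\mcH^{2n+1}(E)<\infty$, (E) gives $H_n(a+Jb)<\infty$ for almost every such $b$. The range of $J$ involves only finitely many coordinates. Fubini's theorem therefore gives $H_n<\infty$ almost everywhere in $N$.

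Suppose next that $z^0$ is planar. By the continuity of blow-ups, we can arrange that $A\ne0$ at every point of $\mathcal I\cap(N\times\overline\mcB)$. Fix all coordinates of $a$ except $a_1$, and put $s=-k_1a_1$. By (A1)--(A3) we obtain a monotone family near $\overline\mcB$. Corollary \ref{cor:line} and compactness give $H_{2n-1}<\infty$ for almost every $a_1$. By Fubini's theorem, $H_{2n-1}<\infty$ almost everywhere in $N$.

The space $\bbA\times D$ is second countable. So countably many open neighborhoods of the first kind cover the non-planar points of $\mathcal I$, and countably many of the second kind cover the planar points. Discard the corresponding null sets of parameters. This proves (2). Part (1) follows because $n\le2n-1$ and $\Sigma(u_a)$ is closed in $D_a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
The singular set has locally finite length by Theorem \ref{thm:generic}. Applying (E) to the time coordinate gives the last assertion. Near a regular point, Lemma \ref{lem:regular} gives $|\partial_tu|+|\partial_xu|\le C\partial_vu$ in $\{u>0\}$, after the reflection $(x,v)\mapsto(-x,-v)$ if necessary. Under this cone condition, \cite[Theorem 1.1]{JKO} states that the free boundary is locally a $C^{1,\gamma}$ graph for some $\gamma>0$.
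\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $p=-\frac12t+\frac1{4n}|v|^2$ and $D=(-1,1)\times\R^{2n}$. Let $u_a$ solve \eqref{eq:cauchy} with $h=1+k_a$ and $g=p(-1,\cdot)$. Then $u_0\ge p$, with equality for $t\le0$. So the origin is a singular point of $u_0$ with $m=\frac12$. By Proposition \ref{prop:stable}, all points of $\mathcal I$ near $(0,0)$ are non-planar.

Fix a small $\rho>0$, and then a much smaller $\tau>0$. In the box $\{|t|\le\tau,\ |x|\le\rho,\ |v|\le\rho\}$, the polynomial $p$ is positive on the faces $\{t=-\tau\}$ and $\{|v|=\rho\}$. Hence $u_a$ is positive on these faces for $a$ near $0$. By Proposition \ref{prop:T}(a) and (b), $u_0$ vanishes in a neighborhood of $(\tau,0,0)$. By \eqref{eq:nd}, there is $\rho'\in(0,\rho)$ such that $u_a(\tau,x,0)=0$ for all $|x|<\rho'$ and all $a$ near $0$.

For such $x$ and $a$, let $t^*\in(-\tau,\tau]$ be the first time at which $u_a(t,x,\cdot)$ vanishes in $\overline{B_\rho}$, say at $v^*$. Then $|v^*|<\rho$, and $z^*=(t^*,x,v^*)$ is a free boundary point. If it were regular, Lemma \ref{lem:regular} would give a cone in the contact set, with vertex $z^*$ and with a velocity direction as its axis. That cone contains points near $z^*$ with the same $x$ and earlier times, contrary to the choice of $t^*$. So $z^*$ is singular and non-planar. The projection of $\Sigma(u_a)\setminus\pl(u_a)$ to the $x$ variables thus contains $B_{\rho'}$, and the set has positive $\mcH^n$ measure.
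\end{proof}

\end{document}
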